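# Generalized $k$-server is competitive on all metrics, and its ratio is a tower of height $k\pm O(1)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $k\ge3$ it has been open whether the weighted and generalized $k$-server problems admit a competitive ratio depending only on $k$, even on the line. We prove that they do, on all metric spaces: the generalized work function algorithm has ratio at most a tower of twos of height $k+4$. A tower is also necessary. For $k\ge7$, no randomized algorithm for weighted $k$-server on the line achieves a tower of height $k-3$. The same method gives a deterministic $2(k+1)3^k$-competitive algorithm for the $k$-taxi problem on all metrics, improving on $81^{k-1}$.

## 1. Introduction

A central aim of competitive analysis is to obtain guarantees that do not depend on the underlying metric space. Coester and Huang [CH26] introduced monotone embeddings as a route to such guarantees. Their two main targets were a $\operatorname{polylog}(k)$ ratio for randomized $k$-server and any ratio $f(k)$ for $k$-taxi. The first has since been announced [OAI26] and the second obtained [CHP26]. The deterministic $k$-server conjecture has also been proved [CKZ26]. For two other classical generalizations of $k$-server, it has remained unknown whether any ratio $f(k)$ is possible.

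In the **generalized $k$-server problem** [KT04], server $c\in[k]$ moves in its own metric space $(X_c,d_c)$. A request names one point in each space and is served once some server is at its named point. The cost is the total distance moved.

The **weighted $k$-server problem** [FR94] is a special case. All servers share one space, a request is a single point, and server $c$ pays $\alpha_c>0$ per unit of distance. One asks for a ratio independent of the weights.

In the (hard) **$k$-taxi problem**, a request $(a,b)$ is served by moving one of $k$ taxis to $a$. That taxi is then carried to $b$ for free.

An algorithm is $\rho$-competitive if its expected cost is at most $\rho\cdot\mathrm{OPT}$ plus a constant independent of the request sequence.

### Previous results

*Generalized and weighted $k$-server.* On general metrics, Sitters and Stougie [SS06] gave a competitive algorithm for generalized $2$-server. Sitters [Sit14] proved that the generalized work function algorithm $\mathrm{WFA}_\lambda$ is also competitive for $k=2$. No bound depending only on $k$ was known for any $k\ge3$, even for weighted servers on the line; see [BEK17, BEKN18, Hwa26].

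The case of weighted uniform metrics is well understood. There the deterministic ratio is $2^{2^{\Theta(k)}}$ [FR94, BEK17, BEKN18], and the randomized ratio is $2^{\Theta(k)}$ [AC21, BMC26, Hwa26]. To our knowledge, these were also the best lower bounds for general metrics.

*$k$-taxi.* The best bounds on general metrics are due to Coester, Huang and Poon [CHP26]: $9^{k-1}$ with randomization and $81^{k-1}$ deterministically. The deterministic ratio is $\Omega(2^k)$ [CK19].

### New results

Let $\operatorname{tow}(0)=1$ and $\operatorname{tow}(i+1)=2^{\operatorname{tow}(i)}$.

**Theorem 1.** For every $k\ge1$ and all metric spaces $X_1,\dots,X_k$, the deterministic algorithm $\mathrm{WFA}_{1/2}$ for generalized $k$-server satisfies
$$\mathrm{ALG}\le\operatorname{tow}(k+4)\cdot\mathrm{OPT}.$$
For every $\lambda\in(0,1)$, the ratio of $\mathrm{WFA}_\lambda$ is bounded in terms of $k$ and $\lambda$ alone.

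**Theorem 2.** For every $k\ge7$ there are weights for which no randomized algorithm for weighted $k$-server on the real line is $\operatorname{tow}(k-3)$-competitive against an oblivious adversary.

Thus the optimal ratio is $\operatorname{tow}(k\pm O(1))$ for both problems, with or without randomization.

**Theorem 3.** On every metric space, the deterministic algorithm $\mathrm{WFA}_{1/(k+1)}$ for $k$-taxi satisfies
$$\mathrm{ALG}\le2(k+1)3^k\cdot\mathrm{OPT}.$$

For $k\ge5$ this also improves the best randomized bound. A work function algorithm was proposed as a candidate for $k$-taxi in [CK19].

### Method

Coester and Huang [CH26] suggested maintaining a bounded set of relevant points. We also use a bounded list, but only in the analysis. Each configuration in the list comes with a hypothetical future request sequence that is expensive from it and cheap from all earlier configurations in the list.

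The resulting potential descends from the slack potentials of Burley [Bur96] and Sitters [Sit14]. The new feature is the use of whole future sequences, so that an actual request can be absorbed by prepending it to all of them. This reduces competitiveness to an offline property, the absence of long *ladders* (Section 3).

Section 4 excludes long ladders for generalized $k$-server. It uses a multiscale version of the Erdős–Rado sunflower argument [ER60], together with a procedure that combines many almost feasible solutions into a feasible one. That procedure loses one exponential per server. Section 5 turns the obstruction behind this loss into the lower bound. Section 6 treats $k$-taxi and depends only on Section 2. All proofs are self-contained.

## 2. Work functions

A *service system* consists of a metric space $(X,d)$ of configurations, a start $s_0\in X$, and a family of requests. A request is a pair $r=(R,\phi)$, where $\varnothing\ne R\subseteq X$ and $\phi:R\to X$ preserves distances. To serve it, one moves to some $u\in R$, paying the distance, and is then carried to $\phi(u)$ for free. This is a special case of the model of [BBCS21].

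- For generalized $k$-server, $X=\prod_cX_c$ and $d=\sum_cd_c$. The set $R$ consists of the configurations that serve the request, and $\phi$ is the identity.
- For $k$-taxi, $X$ consists of the $k$-element multisets, with the minimum matching distance. For a request $(a,b)$, we have $R=\{x:a\in x\}$ and $\phi(x)=x-a+b$.

For a finite request sequence $\sigma$, let $C_\sigma(x,y)$ be the least cost of starting at $x$, serving $\sigma$, and ending at $y$. Put $\operatorname{opt}(x,\sigma)=\min_yC_\sigma(x,y)$. Both quantities are $1$-Lipschitz in $x$. For a $1$-Lipschitz function $w$ on $X$, define the $1$-Lipschitz function
$$(w\sigma)(y)=\min_x\,[w(x)+C_\sigma(x,y)].$$
On input $r_1,\dots,r_T$, the *work functions* are $w_0=d(s_0,\cdot)$ and $w_t=w_{t-1}r_t$. Thus $\mathrm{OPT}=\min w_T$.

Fix $\lambda\in(0,1)$. On request $r_t=(R,\phi)$, the algorithm $\mathrm{WFA}_\lambda$ moves from $s_{t-1}$ to a point $u_t\in R$ minimizing
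$$w_{t-1}(u)+\lambda\,d(s_{t-1},u),$$
and sets $s_t=\phi(u_t)$.

**We may assume that $X$ is finite.** In both problems, any move that is not needed for the current request can be postponed. Hence each $u\in R$ satisfies $w_{t-1}(u)=w_{t-1}(u')+d(u',u)$ for some $u'\in R$ that uses only initial points and points of requests seen so far. As $\lambda<1$, the algorithm's minimum is attained, and only at such configurations. To analyze a given input, we can therefore restrict each space to the points appearing in that input.

Say that $x$ *descends to* $x'$ under $w$ if $w(x)=w(x')+d(x,x')$. Define
$$G_w(x,\sigma)=\min_y\,[(w\sigma)(y)+\lambda C_\sigma(x,y)]-w(x).$$

**Lemma 2.1.** Let $w$ be $1$-Lipschitz and let $r=(R,\phi)$.

- **(a)** $G_w(x,\sigma)\le(1+\lambda)\operatorname{opt}(x,\sigma)$.
- **(b)** If $x$ descends to $x'$ under $w$, then $G_w(x',\sigma)\ge G_w(x,\sigma)+(1-\lambda)d(x,x')$.
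- **(c)** Under $wr$, every point descends to a point of $\phi(R)$. Under $w_0$, every point descends to $s_0$.
- **(d)** For $u\in R$,
$$w(u)=(wr)(\phi u),\qquad \operatorname{opt}(u,r\sigma)=\operatorname{opt}(\phi u,\sigma),\qquad G_w(u,r\sigma)=G_{wr}(\phi u,\sigma).$$
- **(e)** $G_w(s,r)=\min_{u\in R}[w(u)+\lambda d(s,u)]-w(s)$.

*Proof.* For (a), let $y$ be the endpoint of an optimal solution from $x$. For (b), note that $G_w(\cdot,\sigma)+w$ is $\lambda$-Lipschitz.

We have $(wr)(y)=\min_{u\in R}[w(u)+d(\phi u,y)]$. Since $\phi$ preserves distances, $(wr)(\phi u)=w(u)$ and $C_{r\sigma}(u,y)=C_\sigma(\phi u,y)$ for $u\in R$. These identities and the definition of $w_0$ give (c) and (d).

For (e), $G_w(s,r)+w(s)$ is the minimum over $y\in X$ and $u,v\in R$ of
$$w(u)+d(\phi u,y)+\lambda d(s,v)+\lambda d(\phi v,y).$$
This expression is at least $w(u)+\lambda d(s,u)$, with equality for $v=u$ and $y=\phi u$. ∎

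Write $\nabla_t=G_{w_{t-1}}(s_{t-1},r_t)$. The next lemma is the usual extended-cost argument [CL92, Bur96].

**Lemma 2.2.** Let $\mu>0$. Suppose a potential $\Phi$ satisfies $\Phi(w_0)\ge0$, $\Phi(w_T)\le\min w_T$, and $\Phi(w_{t-1})\le\Phi(w_t)-\mu\nabla_t$ for all $t$. Then $\mathrm{ALG}\le\mathrm{OPT}/(\lambda\mu)$.

*Proof.* By Lemma 2.1(d,e), $\nabla_t=w_t(s_t)-w_{t-1}(s_{t-1})+\lambda d(s_{t-1},u_t)$. Summing gives $\lambda\,\mathrm{ALG}\le\sum_t\nabla_t\le\mathrm{OPT}/\mu$. ∎

## 3. A general criterion for competitiveness

An **$\eta$-ladder of length $m$** consists of configurations $x_1,\dots,x_m$, request sequences $\sigma_1,\dots,\sigma_m$, and scales $\delta_1\ge\dots\ge\delta_m\ge0$ such that
$$\operatorname{opt}(x_i,\sigma_j)\le\delta_j\quad\text{for all }i<j,\qquad\operatorname{opt}(x_j,\sigma_j)>\eta\,\delta_j\quad\text{for all }j.$$

**Theorem 3.1.** Let $\eta\ge1$ and $m\ge1$. If a finite service system has no $\eta$-ladder of length $m$, then $\mathrm{WFA}_\lambda$ satisfies
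$$\mathrm{ALG}\le\frac1\lambda\Bigl(1+\frac{2\eta m}{1-\lambda}\Bigr)^m\,\mathrm{OPT}.$$

*Proof.* Define $\theta$ by $1/\theta=1+2\eta m/(1-\lambda)$. A *certificate* is a list $(x_0;x_1,\sigma_1;\dots;x_m,\sigma_m)$ of configurations and request sequences. Given $w$, put
$$e_j=\max_{0\le i<j}\operatorname{opt}(x_i,\sigma_j),\qquad g_j=G_w(x_j,\sigma_j)-2\eta j\,e_j.$$
The *value* of the certificate is
$$w(x_0)-\sum_{j=1}^m\theta^jg_j.$$
Let $\Phi(w)$ be the infimum of all values. We verify Lemma 2.2 with $\mu=\theta^m$.

**Descending does not increase the value.** Replace $x_i$ by a point to which it descends, at distance $\rho$. By Lemma 2.1(b), or directly if $i=0$, the $i$th term of the value falls by at least $\theta^i(1-\lambda)\rho$. Each later $e_j$ rises by at most $\rho$. So the later terms rise in total by at most
$$2\eta m\rho\,\frac{\theta^{i+1}}{1-\theta}=\theta^i(1-\lambda)\rho.$$

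**Boundary values.** Under $w_0$ we may descend every $x_j$ to $s_0$. Then $g_j\le(1+\lambda-2\eta j)e_j\le0$ by Lemma 2.1(a), so $\Phi(w_0)\ge0$. Taking every $x_j$ to be one minimizer of $w$, and every $\sigma_j$ to be empty, shows that $\Phi(w)\le\min w$.

**One entry can always be deleted.** Delete the pair $(x_j,\sigma_j)$, where $1\le j\le m$, and shift the later pairs one position forward. For $l>j$, the quantity $g_l$ becomes at least $g_l+2\eta e_l$, and its weight becomes $\theta^{l-1}$. Hence the weighted sum of the $g$'s changes by at least $\theta^j(H_j-g_j)$, where
$$H_j=\sum_{l=j+1}^m\theta^{l-j-1}\bigl[(1-\theta)g_l+2\eta e_l\bigr].$$
We claim that $g_j\le H_j$ for some $j$, so that this deletion does not increase the value.

Suppose instead that $g_j>H_j$ for all $j$. We have $H_m=0$ and
$$H_{j-1}=(1-\theta)g_j+\theta H_j+2\eta e_j\ge H_j+2\eta e_j.$$
Therefore $g_j>H_j\ge2\eta\sum_{l>j}e_l$. Set $\delta_j=\sum_{l\ge j}e_l$. These scales are nonincreasing, and $\operatorname{opt}(x_i,\sigma_j)\le\delta_j$ for $i<j$. Moreover,
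$$2\operatorname{opt}(x_j,\sigma_j)\ge G_w(x_j,\sigma_j)=g_j+2\eta je_j>2\eta\delta_j.$$
This is an $\eta$-ladder of length $m$, a contradiction.

**One request.** Let $r_t=(R,\phi)$ and take any certificate for $w_t$. By descending, we may assume that $x_j=\phi(v_j)$ with $v_j\in R$ for every $j$. Replace each $x_j$ by $v_j$ and each $\sigma_j$ by $r_t\sigma_j$. By Lemma 2.1(d), the result is a certificate for $w_{t-1}$ with the same value.

Delete one pair without increasing the value, and append $(s_{t-1},r_t)$ in position $m$. All earlier configurations lie in $R$, so the new pair has $e_m=0$ and $g_m=\nabla_t$. Thus $\Phi(w_{t-1})\le\Phi(w_t)-\theta^m\nabla_t$. ∎

## 4. Generalized $k$-server has no long ladders

This section is purely offline. We write $d_c(x,y)$ for the distance between the $c$th coordinates of $x$ and $y$. We allow the product of zero spaces, which is a single configuration that serves no request.

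Given a sequence $\sigma$ of $T$ requests, a *path* is any sequence of configurations $y(0),\dots,y(T)$. It starts at $y(0)$ and has length $\sum_td(y(t-1),y(t))$. It *misses* request $t$ if $y(t)$ does not serve that request.

Set $N_0=2$ and, for $h\ge1$,
$$q_h=N_{h-1}^{\,h+1},\qquad m_h=(2hq_h)^{h+1},\qquad\eta_h=5hq_h,\qquad N_h=16^{m_h}.$$
Note that $q_h\ge4$, $\eta_h\ge20$, and $m_h\ge16h^2q_h\ge64h^2$.

We prove the following statement by induction on $h$. It is a metric analogue of the near-unanimity operations of universal algebra.

> **Repair$(h)$.** Consider a product of at most $h$ spaces. Suppose that $N_h$ paths start at $x$, each has length at most $L$, and every request of $\sigma$ is missed by at most one of them. Then $\operatorname{opt}(x,\sigma)\le N_hL$.

Repair$(0)$ holds because its hypothesis forces $\sigma$ to be empty.

**Lemma 4.1 (more exceptions).** Assume Repair$(h)$, and let $e\ge0$ be an integer. Suppose that $N_h^e$ paths of length at most $L$, in a product of at most $h$ spaces, start at $x$. If each request of $\sigma$ is missed by at most $e$ of them, then $\operatorname{opt}(x,\sigma)\le N_h^eL$.

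*Proof.* The case $e=0$ is trivial. For $e\ge1$, split the paths into groups of size $N_h$. For each group, apply Repair$(h)$ to the subsequence of requests missed by at most one member. This gives a path from $x$ of length at most $N_hL$ that misses only requests missed by at least two members. Each request is missed by at most $\lfloor e/2\rfloor\le e-1$ of the $N_h^{e-1}$ new paths. Apply induction on $e$. ∎

**Lemma 4.2 (multiscale sunflower).** Let $h,q\ge1$ and $m\ge(2hq)^{h+1}$. Let $x_1,\dots,x_m$ lie in a product of $h$ spaces, and let $\delta_1\ge\dots\ge\delta_m\ge0$. Then there are an index $j$, a set $P\subseteq[j-1]$ of size $q$, and a set $I\subseteq[h]$ such that:

1. $d_c(x_i,x_j)\le4\delta_j$ for all $i\in P$ and $c\in I$;
2. $d_c(x_i,x_{i'})>2\delta_j$ for all distinct $i,i'\in P$ and all $c\notin I$.

*Proof.* Call a pair $(S,I)$, with $S\subseteq[m]$ and $I\subseteq[h]$, *admissible* if $|S|\ge(2hq)^{h+1-|I|}$ and
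$$d_c(x_i,x_{i'})\le4\delta_{\max S}\qquad\text{for all }i,i'\in S,\ c\in I.$$
The pair $([m],\varnothing)$ is admissible. Choose an admissible pair with $|I|$ largest, and let $j=\max S$.

Let $P$ be a maximal subset of $S\setminus\{j\}$ satisfying condition 2. If $|P|\ge q$, any $q$ of its members suffice. This always happens when $I=[h]$, because condition 2 is then vacuous.

Suppose $|P|<q$, so that $I\ne[h]$. By maximality, every $x_i$ with $i\in S\setminus\{j\}$ is within $2\delta_j$ of some $x_{i'}$, $i'\in P$, in some coordinate $c\notin I$. One pair $(i',c)$ works for a set $S'$ of at least $(|S|-1)/(hq)\ge|S|/(2hq)$ indices. Since $\delta_{\max S'}\ge\delta_j$, the pair $(S',I\cup\{c\})$ is admissible, a contradiction. ∎

**Lemma 4.3 (domination).** Let $h\ge1$ and assume Repair$(h-1)$. Let $x_1,\dots,x_{m_h}$ lie in a product of $h$ spaces, and let $\delta_1\ge\dots\ge\delta_{m_h}\ge0$. Then some index $j$ satisfies one of the following.

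- **(a)** $d(x_i,x_j)\le4h\delta_j$ for some $i<j$.
- **(b)** For every sequence $\sigma$ the following holds. If there are paths $y_1,\dots,y_{j-1}$ of length at most $\delta_j$, with $y_i$ starting at $x_i$, such that each request is missed by at most one of them, then $\operatorname{opt}(x_j,\sigma)\le\eta_h\delta_j$.

In particular, generalized $h$-server has no $\eta_h$-ladder of length $m_h$.

*Proof.* Apply Lemma 4.2 with $q=q_h$ to obtain $j$, $P$ and $I$. If $I=[h]$, then (a) holds. Otherwise, take $\sigma$ and paths as in (b).

For $c\notin I$, the paths $y_i$ with $i\in P$ have pairwise distinct $c$th coordinates at all times. Indeed, these coordinates start more than $2\delta_j$ apart and each moves at most $\delta_j$. So at most one of these paths serves a given request through coordinate $c$.

Project these $q_h$ paths, and the requests, onto the coordinates in $I$. Each projected request is then missed by at most $h+1$ projected paths. Change the starting point of each projected path to the projection of $x_j$. The lengths are now at most $(4h+1)\delta_j\le5h\delta_j$.

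Since $|I|\le h-1$, Lemma 4.1 with $e=h+1$ shows that the servers in $I$ alone can serve $\sigma$ from $x_j$ at cost at most $5hq_h\delta_j$. This proves (b).

Finally, suppose the $x_j$ and $\delta_j$ belong to a ladder. In case (a), $\operatorname{opt}(x_j,\sigma_j)\le(4h+1)\delta_j$. In case (b), use optimal paths for $\sigma_j$ from the earlier configurations. Either way $\operatorname{opt}(x_j,\sigma_j)\le\eta_h\delta_j$, a contradiction. ∎

**Lemma 4.4.** For $h\ge1$, Repair$(h-1)$ implies Repair$(h)$.

*Proof.* As $N_h\ge N_{h-1}$, we may assume there are exactly $h$ spaces. Write $m=m_h$ and $\eta=\eta_h$, and keep only $2^m$ of the given paths. The plan is to cut time recursively into intervals until Lemma 4.3 gives a cheap solution for each interval, and then to join these solutions.

Define a clock
$$\ell(t)=\sum_{t'=1}^t\max_y\,d\bigl(y(t'-1),y(t')\bigr),$$
where the maximum is over the $2^m$ paths. Then $\ell(T)\le2^mL$. For an interval $J=\{a,\dots,b\}$ of times, put $\|J\|=\ell(b)-\ell(a)$. Every path moves at most $\|J\|$ within $J$. Write $\sigma|J$ for the requests at the times in $J$; time $0$ carries no request.

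**A tree of intervals.** We build a tree of depth $m$. Each node $v$ has an interval $J_v$ with first time $a_v$, a set $P_v$ of paths, an *anchor* configuration $z_v$, and numbers $\Delta_v,\delta_v\ge0$. At depth $j$ these satisfy:

- $|P_v|\ge2^{m-j}$, $\ \Delta_v=10h\,2^j\delta_v$, and $\|J_v\|\le\delta_v/2$;
- the anchor $z_v$ and the positions at time $a_v$ of the paths in $P_v$ form a set of diameter at most $\Delta_v$.

The root has interval $\{0,\dots,T\}$, all $2^m$ paths, anchor $x$, and $\delta_{\rm root}=2^{m+1}L$.

Let $v$ have depth $j-1<m$. Its children partition $J_v$ from left to right. A child $u$ is defined as follows.

1. Let $a_u$ be the first time of $J_v$ not yet covered.
2. Let $\Delta_u$ be the diameter of the positions of $P_v$ at time $a_u$, and put $\delta_u=\Delta_u/(10h\,2^j)$.
3. Let $J_u$ be the longest subinterval of $J_v$ that starts at $a_u$ and has $\|J_u\|\le\delta_u/2$.
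4. Take two paths of $P_v$ that attain the diameter at time $a_u$. At that time, every path of $P_v$ is at distance at least $\Delta_u/2$ from one of the two. So one of the two, the *witness* $y_u$, is at distance at least $\Delta_u/2$ from at least half of the paths in $P_v$. Let $P_u$ consist of those paths, and put $z_u=y_u(a_u)$.

The invariants hold for $u$. Also $\Delta_u\le\Delta_v+2\|J_v\|\le2\Delta_v$, so $\delta_u\le\delta_v$. For consecutive children $u,u'$, maximality of $J_u$ gives $\ell(a_{u'})-\ell(a_u)>\delta_u/2$. Bounding the last child separately, we obtain
$$\sum_{u\text{ child of }v}\delta_u\le2\|J_v\|+\delta_v\le2\delta_v,\qquad\text{and hence}\qquad\sum_{u\text{ child of }v}\Delta_u\le4\Delta_v.\tag{1}$$

**Every branch contains a good node.** Call $u$ *good* if $\operatorname{opt}(z_u,\sigma|J_u)\le2\eta\delta_u$. Let $u_1,\dots,u_m$ be the non-root nodes of a branch, in order of depth.

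Suppose $\Delta_{u_j}=0$ for some $j$. Then throughout $J_{u_j}$ all paths of the parent's set stay at $z_{u_j}$. There are at least two of them, so $z_{u_j}$ serves every request in this interval, and $u_j$ is good.

Otherwise $y_{u_j}\notin P_{u_j}$ for all $j$, so the $m$ witnesses are distinct members of our family of paths. Choose $t\in J_{u_m}$, and put $x_j=y_{u_j}(t)$ and $\delta_j=\delta_{u_j}>0$. These scales are nonincreasing. For $i<j$ we have $y_{u_j}\in P_{u_i}$, so
$$d(x_i,x_j)\ge\Delta_{u_i}/2-2\|J_{u_i}\|\ge(10h-1)\delta_i>4h\delta_j.$$
Thus alternative (b) of Lemma 4.3 holds for some $j$.

For each $i<j$, consider the path that starts at $x_i$ and then follows $y_{u_i}$ through the requests of $J_{u_j}$. Since $t\in J_{u_j}$, its length is at most $2\|J_{u_j}\|\le\delta_j$. Each request is missed by at most one of these paths. Hence $\operatorname{opt}(x_j,\sigma|J_{u_j})\le\eta\delta_j$. As $d(x_j,z_{u_j})\le\delta_j/2$, the node $u_j$ is good.

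**Joining the solutions.** Let $F(v)$ be the least cost of serving $\sigma|J_v$, starting and ending at $z_v$. If $v$ is good, then $F(v)\le4\eta\delta_v\le\eta\Delta_v$.

For any non-leaf $v$, we may visit the anchors of its children in order, perform each child's tour, and return. The first anchor is within $\Delta_v$ of $z_v$. Consecutive anchors satisfy $d(z_u,z_{u'})\le\Delta_u+\ell(a_{u'})-\ell(a_u)$. By (1),
$$F(v)\le2\bigl(\Delta_v+4\Delta_v+\|J_v\|\bigr)+\sum_uF(u)\le\eta\Delta_v+\sum_uF(u).$$
Expand this recursion from the root, stopping at good nodes. Using (1) again,
$$\operatorname{opt}(x,\sigma)\le\eta\sum_v\Delta_v\le\eta\cdot\tfrac43\,4^m\cdot20h\,2^mL\le27h\eta\,8^mL.$$
Finally $27h\eta=135h^2q_h\le9m\le2^m$, so the cost is at most $16^mL=N_hL$. ∎

**Proof of Theorem 1.** By Lemma 4.4, Repair$(h)$ holds for all $h$. By Lemma 4.3, generalized $k$-server has no $\eta_k$-ladder of length $m_k$. Theorem 3.1 now bounds the ratio of $\mathrm{WFA}_\lambda$ in terms of $k$ and $\lambda$.

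For $\lambda=1/2$, since $\eta_k\le m_k$ and $m_k\ge64$, the ratio is at most
$$2(1+4\eta_km_k)^{m_k}\le2^{m_k^2}.$$
The definitions give $\log_2m_{h+1}\le5(h+2)^2m_h\le m_h^2$, and therefore $3m_{h+1}^2\le2^{3m_h^2}$. Also $3m_1^2=12288\le\operatorname{tow}(4)$. By induction $3m_k^2\le\operatorname{tow}(k+3)$, so the ratio is at most $\operatorname{tow}(k+4)$. ∎

## 5. The tower lower bound

All requests will lie in $[0,1]$. Projecting positions onto this interval preserves service and does not increase cost, so we assume that all servers stay in it.

A moving point *chases* a sequence of sets if it visits the sets in order. We use light servers to simulate requests of the form "some heavier server must visit the set $S$", in the spirit of the uniform-metric lower bounds [BEK17, AC21]. On the line, each additional server will exponentiate the possible size of $S$. The following lemma is the source of this growth.

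**Lemma 5.1.** For every $j\ge1$ and $0<\varepsilon\le1$ there is a finite sequence $\Gamma_j(\varepsilon)$ of $j$-element subsets of $[0,\varepsilon]$, each with a label in $\{0,1\}^j$, such that all labels occur and:

1. chasing all the sets requires movement at least $1$, from any start;
2. for each label, the sets with other labels can be chased by a closed walk from $0$ of length at most $\varepsilon$.

*Proof.* For $j=1$, alternate sufficiently often between $\{0\}$ and $\{\varepsilon/2\}$, labelled $0$ and $1$.

To pass from $j$ to $j+1$, put $b=\varepsilon/4$, $n=\lceil8/\varepsilon\rceil$ and $\varepsilon'=\varepsilon/(8n)$. The sequence has $n$ rounds, each consisting of two halves:

- $\Gamma_j(\varepsilon')$, with the point $b$ added to every set and $0$ prefixed to every label;
- the translate $b+\Gamma_j(\varepsilon')$, with the point $0$ added to every set and $1$ prefixed to every label.

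In each round, a chaser either crosses the gap between $[0,\varepsilon']$ and $[b,b+\varepsilon']$, or chases a complete copy of $\Gamma_j(\varepsilon')$. Either way it moves at least $\varepsilon/8$. This proves property 1.

For property 2, use $0$ as a base if the omitted label begins with $0$, and use $b$ otherwise. In the half located at the base, follow the closed walk given by induction. In the other half, wait at the base. The total length is at most $2b+n\varepsilon'\le\varepsilon$. ∎

Fix the number $k$ of servers for the rest of this section.

**Lemma 5.2.** Let $q\ge2$, and let $S\subset[0,1]$ satisfy $2\le|S|\le\max\{3,2^{q-1}\}$. There is $\gamma=\gamma(S)>0$ such that, for every $A>0$, some finite sequence $\tau$ of subsets of $[0,1]$, with sizes between $2$ and $q$, has the following properties.

1. For each $s\in S$, the sets of $\tau$ not containing $s$ can be chased from any start with movement at most $2k$.
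2. Suppose a *runner* and at most $k-1$ *helpers* move so that each set of $\tau$ in turn contains one of them, and no helper is on $S$ at any of these times. Then the runner moves at least $A$, or some helper moves at least $\gamma$.

*Proof.* If $|S|=3$, take $\gamma=1$ and cycle sufficiently often through the three two-element subsets of $S$. Only one of them avoids a given $s$, which gives property 1. The helpers cannot serve any of them, so in each cycle the runner moves at least the minimum distance in $S$. This gives property 2.

Otherwise $|S|\le2^{q-1}$. Fix a surjection $\pi:\{0,1\}^{q-1}\to S$. For small enough $\gamma$ there are intervals $Z_1,\dots,Z_k\subseteq[0,1]$ of length $\gamma$ such that these intervals and the points of $S$ are pairwise at least $\gamma$ apart. Let $n=\lceil A/\gamma\rceil$. For $c=1,\dots,k$ in turn, present $n$ copies of $\Gamma_{q-1}(\gamma/n)$ translated into $Z_c$. Add to each set the image of its label under $\pi$.

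For property 1, omit a label that is mapped to $s$. For each interval, travelling to it costs at most $1$, and the $n$ closed walks cost at most $\gamma\le1$ in total.

For property 2, suppose every helper moves less than $\gamma$. Each helper then visits at most one interval, so some $Z_c$ is visited by no helper. The runner must chase all $n$ copies associated with $Z_c$.

Consider one such copy. If the runner stays in $Z_c$, it moves at least $1\ge\gamma$. Otherwise it visits some $s\in S$. Since $|S|\ge2$ and all labels occur, some set of this copy avoids $s$, and that set is at distance at least $\gamma$ from $s$. So each copy costs the runner at least $\gamma$, and it moves at least $n\gamma\ge A$ in total. ∎

Let $p_1=2$ and $p_i=\max\{3,2^{p_{i-1}-1}\}$. This sequence begins $2,3,4,8,128,2^{127}$.

**Lemma 5.3 (simulating set requests).** Let $1\le i<k$ and $\varepsilon,\omega>0$. Let $\mathcal S$ be a finite family of subsets of $[0,1]$ with sizes between $2$ and $p_i$. There are weights $\alpha_1,\dots,\alpha_i>0$ and finite sequences $\sigma_S$ of point requests, one for each $S\in\mathcal S$, with the following property. Whenever the *heavy* servers $i+1,\dots,k$ have weights at least $\omega$, and from every starting configuration:

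- **(a)** if a heavy server is on $S$, then $\sigma_S$ can be served at cost at most $\varepsilon$ without moving any heavy server;
- **(b)** every solution for $\sigma_S$ in which no heavy server is ever on $S$ costs at least $2$.

*Proof.* For $i=1$, let $\alpha_1=\varepsilon$, and let $\sigma_S$ alternate sufficiently often between the two points of $S$.

For $i\ge2$, apply Lemma 5.2 with $q=p_{i-1}$. Choose, in this order,
$$\gamma=\min_{S\in\mathcal S}\gamma(S),\qquad n=\Bigl\lceil\frac2{\omega\gamma}\Bigr\rceil,\qquad\alpha_i=\min\Bigl\{\omega,\frac{\varepsilon}{4kn}\Bigr\},\qquad A=\frac2{\alpha_i}.$$
Let $\tau_S$ consist of $n$ repetitions of the sequence given by Lemma 5.2 for $S$ and $A$. Let $L$ be the largest number of sets in any $\tau_S$.

Apply the induction hypothesis to the family of all sets occurring in the sequences $\tau_S$, with $\varepsilon/(2L)$ in place of $\varepsilon$ and $\alpha_i$ in place of $\omega$. This fixes $\alpha_1,\dots,\alpha_{i-1}$ and gives a block of point requests for each such set. Obtain $\sigma_S$ by replacing every set of $\tau_S$ by its block.

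For (a), suppose a heavy server is at $s\in S$. Let server $i$ chase the sets that avoid $s$, at cost at most $2kn\alpha_i\le\varepsilon/2$. By induction, each block then costs at most $\varepsilon/(2L)$.

For (b), suppose such a solution costs less than $2$. By induction, during each block one of the servers $i,\dots,k$ visits the corresponding set. Apply property 2 of Lemma 5.2 with server $i$ as runner and the heavy servers as helpers. Server $i$ moves less than $A$, so in each of the $n$ repetitions some heavy server moves at least $\gamma$. The cost is then at least $n\omega\gamma\ge2$, a contradiction. ∎

It remains to show that chasing large sets online is hard on the line. We give a short proof, using a random-walk idea that also underlies the lower bounds of [BCR23].

**Lemma 5.4.** Let $\rho_j=1+(j-1)/400$. For every $j\ge1$ there is a finitely supported distribution on finite sequences of subsets of $[0,1]$, with sizes between $\min\{2,j\}$ and $j$, such that:

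1. every deterministic online chaser has expected movement at least $1$, from any start;
2. the shortest closed walk from $0$ that chases the sequence has expected length at most $1/\rho_j$.

*Proof.* For $j=1$, use $\{0\},\{1/2\},\{0\}$. Suppose the distribution for $j$ is given. Let $\rho=\rho_j$, let $L$ be the maximum number of sets in one of its sequences, and put $n=\lceil784\rho^2\rceil$.

Play $n$ independent rounds. A round first requests $\{0,3\}$ and then selects a site $a\in\{0,3\}$ uniformly at random. It then presents $L$ independent samples of the given distribution, scaled by $1/L$ and translated by $a$, with the other site added to every set.

*Online cost.* With probability $1/2$, the chaser is at the selected site after the first request of a round. Condition on this event and on the past. Let $E$ be the event that the chaser uses the other site later in the round. The first such move costs at least $2$.

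Define a modified chaser that, in place of this move, finishes the current sample inside $[a,a+1/L]$ and then stops. Finishing costs at most $1$. So the original cost is at least the modified cost plus $\mathbf 1_E$.

Whether the modified chaser begins a given sample depends only on earlier samples, and this happens with probability at least $1-\Pr[E]$. Each sample that it begins costs it at least $1/L$ in conditional expectation. Its expected cost is thus at least $1-\Pr[E]$, and the original chaser's is at least $1$. Over all rounds, the expected online cost is at least $n/2$.

*Offline cost.* Use as a base the site that is selected less often. Let $W$ be the difference between the two selection counts. By Hölder's inequality,
$$\mathbb E|W|\ge\frac{(\mathbb EW^2)^{3/2}}{(\mathbb EW^4)^{1/2}}\ge\sqrt{n/3}\ge\frac{\sqrt n}2.$$
A round that selects the base costs at most $1/\rho$ in expectation, and the other rounds are free. Including travel to and from the base, the expected cost is at most
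$$6+\frac{n/2-\sqrt n/4}{\rho}\le\frac n{2\rho}-1.$$

Now scale everything by $2/n$. All points then lie in $[0,1]$, and the expected online cost is at least $1$. Since $n\le785\rho^2$, the expected offline cost is at most
$$\frac1\rho-\frac2n\le\frac1\rho-\frac1{400\rho^2}\le\frac1{\rho+1/400}.\qquad∎$$

**Proof of Theorem 2.** Take the distribution of Lemma 5.4 with $j=p_{k-1}$. Let $\mathcal S$ be the family of sets that occur, and let $L$ be the maximum number of sets in a sequence. Set $\alpha_k=1$, and apply Lemma 5.3 with $i=k-1$, $\omega=1$ and $\varepsilon=1/(\rho_jL)$.

Start all servers at $0$; any other start changes only an additive constant. Present $n$ independent samples, replacing each set $S$ by $\sigma_S$. Offline, let server $k$ chase the sets. By Lemma 5.3(a),
$$\mathbb E[\mathrm{OPT}]\le n(1/\rho_j+L\varepsilon)=2n/\rho_j.$$

Any deterministic online server algorithm yields an online chaser. On receiving $S$, the chaser simulates the algorithm on $\sigma_S$ and follows server $k$. If that server does not visit $S$, the chaser makes a round trip to $S$, of length at most $2$. In that case the algorithm has paid at least $2$ on $\sigma_S$, by Lemma 5.3(b). The chaser therefore pays at most $2\,\mathrm{ALG}$, and Lemma 5.4 gives $\mathbb E[\mathrm{ALG}]\ge n/2$.

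By averaging, the same bound holds for randomized algorithms. Letting $n\to\infty$, the competitive ratio is at least $\rho_j/4>p_{k-1}/1600$. Finally, $p_6=2^{127}\ge1600\operatorname{tow}(4)$, and induction gives $p_i\ge1600\operatorname{tow}(i-2)$ for all $i\ge6$. ∎

## 6. The $k$-taxi problem

For taxis we use a more economical certificate, whose length is controlled by a shrinking set of taxis. Potentials built from injective matchings of nested sets of taxis were introduced in [CHP26]. We combine that idea with the future sequences of Section 3.

For multisets with $|A|\le|B|$, let $D(A,B)$ be the minimum cost of an injective matching of $A$ into $B$. The triangle inequality gives $D(A+v,B+v)=D(A,B)$. For nonempty $A$, let $\operatorname{opt}(A,\sigma)$ be the least cost of serving $\sigma$ with $|A|$ taxis starting at $A$.

For a configuration $x$ and $1\le|A|\le k$, define the *slack*
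$$\operatorname{sl}_w(x,A)=\sup_\sigma\,\bigl[G_w(x,\sigma)-(1+\lambda)\operatorname{opt}(A,\sigma)\bigr].$$
Enlarging $A$ cannot decrease the slack. Moving the points of $A$ by a total distance $\rho$ changes it by at most $(1+\lambda)\rho$. Since $\operatorname{opt}(x,\sigma)\le D(A,x)+\operatorname{opt}(A,\sigma)$, Lemma 2.1(a) gives
$$\operatorname{sl}_w(x,A)\le(1+\lambda)D(A,x).\tag{2}$$

**Proof of Theorem 3.** Put $\theta=(1-\lambda)/(3-\lambda)$, so that
$$\frac{2\theta}{1-\theta}=1-\lambda.\tag{3}$$
A *certificate* now consists of an integer $m\ge0$, configurations $x_0,\dots,x_m$, and *cores*
$$x_0=A_0\supsetneq A_1\supsetneq\dots\supsetneq A_m.$$
Cores are subsets of the $k$ taxis of $x_0$, and the last core may be empty. The *value* is $w(x_0)-\sum_{j=1}^m\theta^jg_j$, where
$$g_j=\operatorname{sl}_w(x_j,A_{j-1})-(1-\lambda)D(A_j,x_j).$$
There are finitely many certificates. Let $\Phi(w)$ be their minimum value. We verify Lemma 2.2 with $\mu=\theta^k$.

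**Descending does not increase the value.** If $x_j$ with $j\ge1$ descends by a distance $\rho$, its slack rises by at least $(1-\lambda)\rho$, by Lemma 2.1(b). So $g_j$ does not fall.

If $x_0$ descends by $\rho$, move its taxis, and with them the cores, along an optimal matching. Then $w(x_0)$ falls by $\rho$, and each $g_j$ falls by at most $2\rho$. By (3), the value does not increase.

**Boundary values.** Under $w_0$, descend all configurations to $s_0$. Then (2) gives $g_j\le0$ for all $j$, so $\Phi(w_0)\ge0$. Certificates with $m=0$ give $\Phi(w)\le\min w$.

**Claim.** If $r_t=(a,b)$, then $w_t$ has an optimal certificate in which every configuration and every core contains a taxi at $b$.

By Lemma 2.1(c), there are optimal certificates in which every $x_j$ contains $b$. Among these, minimize $m$. Subject to that, maximize the number of cores that contain a taxi at $b$.

Suppose some core has no taxi at $b$, and let $A_j$ be the first such core. Then $j\ge1$, and $A_{j-1}$ contains a taxi $\hat b$ at $b$. Fix a taxi of $x_j$ at $b$, and fix an optimal injection of $A_j$ into $x_j$. Write $\Delta=D(A_j,x_j)$. There are three cases.

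*Case 1: some $v\in A_j$ is matched to the fixed taxi.* Replace $v$ by $\hat b$ in every core $A_i$, $i\ge j$, that contains $v$. The cores remain strictly nested. The quantity $g_j$ rises by at least $(1-\lambda)d(v,b)$, and each later $g_i$ falls by at most $2d(v,b)$. By (3), the certificate remains optimal. It has more cores containing a taxi at $b$, a contradiction.

*Case 2: the fixed taxi is unmatched and $A_j+\hat b\ne A_{j-1}$.* Then $D(A_j+\hat b,x_j)\le\Delta$. Adding $\hat b$ to $A_j$ keeps the cores strictly nested and decreases no $g_i$. This is the same contradiction.

*Case 3: the fixed taxi is unmatched and $A_j+\hat b=A_{j-1}$.* Then $D(A_{j-1},x_j)\le\Delta$, so (2) gives $g_j\le2\lambda\Delta$. Let $U=\sum_{i>j}\theta^{i-j}g_i$. We could truncate the certificate after position $j$ and replace $A_j$ by $\varnothing$. Optimality therefore implies $U\ge(1-\lambda)\Delta$.

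Now delete $x_j$ and $A_j$ from the original certificate. No remaining $g_i$ decreases, since the only affected slack now refers to a larger core. The later weights grow by the factor $1/\theta$. By (3), the weighted sum of the $g$'s changes by at least
$$\theta^j\Bigl(\frac{1-\theta}{\theta}\,U-g_j\Bigr)\ge\theta^j(2\Delta-2\lambda\Delta)\ge0.$$
This contradicts the minimality of $m$, and the claim is proved.

**One request.** Take a certificate as in the claim. Its last core is nonempty, so $m\le k-1$. Choose a taxi of $A_m$ at $b$, and move it to $a$ in $x_0$ and in all cores. In each other $x_j$, also move one taxi from $b$ to $a$. Evaluate the resulting certificate under $w_{t-1}$.

The matching costs are unchanged. By Lemma 2.1(d), so is the work function term. No slack decreases: replace each sequence $\sigma$ by $r_t\sigma$, and use Lemma 2.1(d) together with
$$\operatorname{opt}(A-b+a,\,r_t\sigma)\le\operatorname{opt}(A,\sigma).$$
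So the new certificate has value at most $\Phi(w_t)$.

If $\nabla_t>0$, also append $x_{m+1}=s_{t-1}$ and $A_{m+1}=\varnothing$. The core $A_m$ now contains $a$, so taking $\sigma=r_t$ gives $g_{m+1}\ge\nabla_t$. This term has weight $\theta^{m+1}\ge\theta^k$. Whatever the sign of $\nabla_t$, we obtain
$$\Phi(w_{t-1})\le\Phi(w_t)-\theta^k\nabla_t.$$

By Lemma 2.2, the ratio is at most $\frac1\lambda\bigl(\frac{3-\lambda}{1-\lambda}\bigr)^k$. For $\lambda=1/(k+1)$ this equals
$$(k+1)(3+2/k)^k\le e^{2/3}(k+1)3^k\le2(k+1)3^k.\qquad∎$$
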